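\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\bf R}}
\newcommand{\E}{{\bf E}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cS}{{\cal S}}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\negl}{O(k^{-\infty})}
\numberwithin{equation}{section}

\title{Quantum unique ergodicity for the Dirichlet Laplacian on almost every convex domain of high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet Laplacian on $\phi(\Omega)$, where $\Omega\subset\R^N$ is a smooth convex domain of positive curvature and $\phi$ is a small Gaussian perturbation of the identity with finitely many derivatives. We prove that, if $N$ is large compared with the number of derivatives, then almost surely the whole sequence of eigenfunctions equidistributes in phase space. No assumption is made on the billiard flow, and $\Omega$ may be a ball. In particular, for each $j$ and all large $N$, quantum uniquely ergodic domains are $C^j$-dense among convex domains of positive curvature.
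\end{abstract}

\section{Introduction}

The subject of this paper is the effect of a small deformation $\phi$ of a domain $\Omega\subset\R^N$ on the eigenfunctions of the problem
\begin{equation}\label{problem}
-\Delta u=\lambda u\ \ {\rm in}\ \phi(\Omega),\qquad u=0\ \ {\rm on}\ \partial\phi(\Omega).
\end{equation}
For an eigenvalue of fixed index this effect is small. Barbatis, Burenkov and Lamberti~\cite{bbl} bounded it by a Sobolev norm of $\phi-Id$, with a constant that depends on the eigenvalue and on its neighbours. Such estimates leave open what happens when $\phi$ is fixed and $\lambda\to\infty$. We answer this question for typical deformations of convex domains of high dimension.

Let us describe the result. Let $\Omega$ be smooth and convex with positive principal curvatures, and let $\phi=Id+\Xi$, where
\begin{equation}\label{xi}
\Xi(x)=\varepsilon\sum_{q\in{\bf Z}^N}(1+|q|)^{-r-N/2}\big(g_q\cos q\cdot x+g_q'\sin q\cdot x\big)
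\end{equation}
and $g_q,g'_q$ are independent standard Gaussian vectors in $\R^N$. The field $\Xi$ is almost surely of class $C^{r'}$ for all $r'<r$. Suppose that $r$ exceeds an absolute constant and that $N\ge10^6r^2$. In Theorem~\ref{main} we prove that, almost surely on the event that $\Xi$ is small, {\em every} sequence of normalized eigenfunctions $u_n$ with $\lambda_n\to\infty$ satisfies
\begin{equation}\label{que}
\ip{b(x,-i\lambda_n^{-1/2}\nabla)u_n}{u_n}\to\frac1{|\phi(\Omega)|\,|S^{N-1}|}\int_{\phi(\Omega)}\int_{S^{N-1}}b(x,\xi)\,d\xi\,dx
\end{equation}
for all $b\in C_c^\infty(\R^{2N})$. Here $u_n$ is extended by zero. Property (\ref{que}) is called quantum unique ergodicity (QUE). It implies that $|u_n|^2dx$ tends to the uniform distribution, so that no sequence of whispering gallery modes or of modes concentrated on a periodic orbit survives the deformation.

If the billiard flow is ergodic, (\ref{que}) holds along a subsequence of density one; see G\'erard and Leichtnam~\cite{gl}, Zelditch and Zworski~\cite{zz}, and Hassell and Zelditch~\cite{hz} for boundary values. QUE was conjectured for negatively curved manifolds by Rudnick and Sarnak~\cite{rs}, and proved for Hecke eigenfunctions on compact arithmetic surfaces by Lindenstrauss~\cite{li}. For convex domains the classical results point the other way. Smooth planar domains of positive curvature carry the localized quasimodes of Lazutkin~\cite{la}, and Hassell~\cite{ha} showed that almost every stadium fails to be QUE. We refer to Nonnenmacher~\cite{no} for a recent survey. We know of no earlier example of a convex QUE domain in dimension $N\ge2$.

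The closest work is that of Chatterjee and Galkowski~\cite{cg}. They obtained QUE for non-local perturbations $-(I+S)\Delta$ of the Dirichlet Laplacian, and asked whether one can perturb the domain instead, and whether a generic perturbation suffices. Theorem~\ref{main} answers both questions for convex domains of high dimension. That roughness of the boundary can make eigenfunctions ergodic was predicted by physicists, see Frahm and Shepelyansky~\cite{fs}. For weak random potentials on lattices, we mention the resolvent analysis of Black, Drogin and Hern\'andez~\cite{bdh} and the QUE theorem of Yang and Yin~\cite{yy}. There the unperturbed operator is explicit. Here the coarse part of $\Xi$ is not a small perturbation at high frequency, and nothing is known about the dynamics which it produces.

The proof uses the randomness at two scales. First, moving a small piece of a convex boundary in the imaginary normal direction makes it absorbing. From this we deduce a local law for the resolvent at a very small distance from the real axis. This step combines complex scaling (see Sj\"ostrand and Zworski~\cite{sz}), the idea of averaging by analytic continuation, which goes back to Lloyd~\cite{ll}, and Stein's method in the spirit of Chatterjee~\cite{ch}. Second, the part of $\Xi$ which varies on the scale of the wavelength acts as a Gaussian matrix. The local law allows us to apply the theorems of Bandeira, Boedihardjo and van Handel~\cite{bbh}, which replace this matrix by an operator on a Fock space. We then determine the local correlations of all approximate eigenvectors of that operator.

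We emphasize that both the large dimension and the finite smoothness are used in an essential way. We make no claim for small $N$ or for $C^\infty$ deformations, and we have not tried to optimize the condition on $N$.

Section~\ref{setting} contains the notation and the probabilistic tools. Section~\ref{complex} deals with complex deformations, and Section~\ref{resolvent} with the local law. The Gaussian matrix is introduced in Section~\ref{matrix}. In Section~\ref{boundary} we find the correlations of the normal derivatives of eigenfunctions, and in Section~\ref{final} we deduce (\ref{que}).

\section{General setting}\label{setting}

Let $\Omega$ be a convex domain with $C^\infty$ boundary and positive principal curvatures. After a dilation we may suppose that $\overline\Omega\subset\,]-1,1[^N$. We put $d(x)={\rm dist}(x,\partial\Omega)$. We fix $\varepsilon_0>0$ so small that every $\Phi$ with $\|\Phi-Id\|_{C^{10}}\le3\varepsilon_0$ is a diffeomorphism of $\overline\Omega$ which maps $\partial\Omega$ and the nearby level surfaces of $d$ onto convex surfaces with principal curvatures bounded below. The number $\varepsilon>0$ in (\ref{xi}) is arbitrary. Our standing assumption is
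$$
{\rm(A)}:\qquad \Omega\ \mbox{is as above},\qquad r\ge r_0,\qquad N\ge10^6r^2,
$$
where $r_0$ is a large absolute constant.

We denote by $k$ a large frequency and we set
$$\sigma=k^{-r}.$$
The constants implied by $\lesssim$, $\asymp$, $O(\cdot)$ do not depend on $k$ or on the realization, and all estimates are meant for large $k$. {\em In the expressions $k^C$ and $\sigma^c$ the positive exponents are absolute constants}, which may change from line to line. Thus $k^C$ absorbs constants and powers of $\log k$, and we choose $r_0$ so that $k^C\sigma^c\le\sigma^{c/2}$ whenever such a product occurs. A quantity is negligible if it is $\negl$.

A statement holds {\em with overwhelming probability} (w.o.p.) if, for each $\varepsilon'<2\varepsilon_0$, the probability that it fails and $\|\Xi\|_{C^{10}(\R^N)}\le\varepsilon'$ is negligible. Polynomially many statements which hold uniformly w.o.p.\ hold simultaneously w.o.p.

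Let $H_\Phi$ be the Dirichlet Laplacian on $k\Phi(\Omega)$, pulled back unitarily to $L^2(k\Omega)$. With $J=\nabla\Phi(\cdot/k)$ we have
\begin{equation}\label{pull}
H_\Phi=-{\rm div}({\sf a}\nabla)+{\sf q},\qquad{\sf a}=J^{-1}J^{-t},\qquad{\sf q}=(\det J)^{-1/2}{\rm div}\big({\sf a}\nabla(\det J)^{1/2}\big).
\end{equation}
This formula also defines $H_\Phi$ when $\Phi$ has a small imaginary part, and $H_\Phi:W^{2,2}\cap W_0^{1,2}\to L^2$ depends holomorphically on $\Phi\in C^3$. Real maps with the same boundary values give unitarily equivalent operators. A {\em boundary ball} is a ball centred on the boundary of the dilated domain. All our changes of variables distort the radii of such balls by bounded factors. We denote characteristic functions by $1_U$.

The Cameron--Martin norm of $\Xi$ is equivalent to the norm of $W^{r+N/2,2}$ on the torus. If $\sum t_jY_j$ has Cameron--Martin norm at most $|t|$ for all $t$, then in law
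\begin{equation}\label{split}
\Xi=\Xi'+\sum g_jY_j,
\end{equation}
where the $g_j$ are standard Gaussian variables, $\Xi'$ is a centred Gaussian field of smaller covariance, and all are independent. By scaling, this applies to a small constant multiple of the fields $\rho^rY_j^0((x-x_j)/\rho)$, provided that their supports have bounded overlap and the $Y^0_j$ form a bounded set in $C_c^\infty$. It applies in the same way to the part of $\Xi$ with frequencies in a ball, or outside a ball, if the $Y_j$ are projected onto those frequencies.

Finally, let $X=X_0+\sum g_jX_j$, with Hermitian matrices $X_j$ of size $k^{O(1)}$. We put
$$
s(X)=\Big\|\sum_{j\ge1}X_j^2\Big\|^{1/2},\qquad v(X)=\sup_{|t|=1}\Big\|\sum_{j\ge1}t_jX_j\Big\|_{HS},\qquad X_{\rm free}=X_0+\sum X_j\otimes({\sf l}_j+{\sf l}_j^*).
$$
Here the ${\sf l}_j$ are the creation operators on the full Fock space ${\cal F}$, so that ${\sf l}_i^*{\sf l}_j=\delta_{ij}$. We write $O$ for $O\otimes I$, and $\E_0$ for the compression to the vacuum. By the matrix Khintchine inequality (see Tropp~\cite{tr}),
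\begin{equation}\label{nck}
\|X-X_0\|\le s(X)\log k\ \ \mbox{w.o.p.},\qquad\mbox{while}\qquad\|X_{\rm free}-X_0\|\le2s(X).
\end{equation}
The first bound holds with $\log^4k$ if $g_j$ is replaced by $g_j^2-1$. If $s(X),v(X)\le1$, then \cite[Theorems 2.1 and 2.8]{bbh} give
\begin{gather}
{\rm spec}\,X\subset{\rm spec}\,X_{\rm free}+O(v(X)^{1/2}\log k)\quad\mbox{w.o.p.},\label{bbh1}\\
\|\E(X-Y)^{-1}-\E_0(X_{\rm free}-Y)^{-1}\|\le v(X)^2\|(\im Y)^{-5}\|\label{bbh2}
\end{gather}
for every matrix $Y$ with $\im Y>0$.

\section{Complex perturbation of $\phi$}\label{complex}

In this section and the next, $\delta$ is one of the numbers $\delta_1=1/(10r)$ and $\delta_2=\delta_1/20$. We set
$$
\mu=k^{-\delta},\qquad R=\mu^4,\qquad\omega=(k\mu^2)^{-1},\qquad z_*=1+i\omega .
$$
By (A) we have
\begin{equation}\label{param}
\mu^{N/1000}\le\sigma,\qquad kR^{r+3}\ge k^{1/2}.
\end{equation}
The spectral parameter $z$ satisfies $|z-1|\le k^{-2}$ and $\im z\ge\sigma^{5/2}$. We write $\Xi=\Xi^\flat+\Xi^\sharp$, where $\Xi^\flat$ contains the frequencies $|q|\le k\mu$. Since $\mu^{-r}\le k$, we have $\|\Xi^\sharp\|_{C^{10}}\le k^C\sigma$ w.o.p.

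Let $\{x_j\}$ be a maximal $R$-separated subset of $\partial\Omega$. Let $\zeta(t)=e^{-1/(1-t)}$ for $t<1$ and $\zeta(t)=0$ for $t\ge1$, and put
$$
\beta_j=\zeta\big(|x-x_j|^2/(4R)^2\big),\qquad\vartheta_j=\beta_j\,\zeta(d/R^3).
$$
We apply (\ref{split}) to $\Xi^\flat$ and to the fields $R^r\beta_j\,p((x-x_j)/R)$, where $p$ runs through a basis of the affine vector fields. Projecting these fields onto $|q|\le k\mu$ changes them negligibly. We condition on $\phi'=Id+\Xi'$.

Consider the outer unit normal at $\phi'(x)$ to the image under $\phi'$ of the level surface of $d$ through $x$, and let $n_j(x)$ be its Taylor polynomial of degree one at $x_j$. After an orthogonal change of the Gaussian variables attached to $x_j$, one of them, $g_j$, is the coefficient of a multiple of $\beta_jn_j$. We condition on the others. We may also condition on the event that all these variables are bounded by $\log k$. Since $\beta_j$ is a constant multiple of $\vartheta_j$ on $\partial\Omega$, the map $Id+\Xi^\flat$ has the same boundary values as a map
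$$
\Phi^\flat=\Phi_0+\sum_j\tau_jg_j\big(\vartheta_jn_j+\negl\big),\qquad\tau_j\asymp R^r,
$$
which is affine in $g=(g_j)$. We have $\|\Phi^\flat-\phi'\|_{C^{10}}\le R^2$ and, by Bernstein's inequality,
\begin{equation}\label{smooth}
\|\Phi^\flat\|_{C^n}\lesssim(k\mu)^{n-2},\qquad n\ge2.
\end{equation}
Let $\{\varphi_i\}$ be a smooth partition of unity on the torus at scale $(k\mu)^{-1}$, and let $\varphi$ be the sum of those $\varphi_i$ whose supports meet $\partial\Omega$. We put
$$
\Phi=\Phi^\flat+\varphi\,\Xi^\sharp,\qquad H=H_\Phi,\qquad H^\flat=H_{\Phi^\flat},\qquad V=H-H^\flat.
$$
Then $\Phi(\Omega)=\phi(\Omega)$ and $\|V\|_{W^{2,2}\to L^2}\le k^C\sigma$.

\begin{lemma}\label{absorb}
Let {\rm(A)} be satisfied. Let $g_i$ be real for $i\ne j$, and let $|\re g_j|\le\log k$ and $0\le\im g_j\le1$. Let $E$ be $H$ or $H^\flat$.
\begin{itemize}
\item[(i)] We have $\|(E-z)^{-1}\|\lesssim1/\im z$. The same holds for $z=z_*$.
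\item[(ii)] If $\im g_j=1$, then $1_{kU'}(E-z)^{-1}1_{kU}$ is negligible, where $U=\{|x-x_j|\le2R,\ d\le R^3/2\}$ and $U'=\{|x-x_j|\ge3R\}$.
\end{itemize}
\end{lemma}
{\em Proof.} {\em Step 1.} We transfer all functions to the image of $\Omega$ under the real part of the map. Up to negligible terms, the map becomes $Id+itY$, where $Y=\vartheta n_j$, $\vartheta=\vartheta_j$ and $t=\tau_j\im g_j$. Where $\vartheta<e^{-\log^2k}$, all derivatives of $\vartheta$ are negligible. Elsewhere $|\nabla^n\vartheta|\le R^{-4n}\vartheta$ for $n\le3$, and
$$
\nabla\log\vartheta=\lambda\nu+O(R^{-1}\log^4k),\qquad R^{-3}\lesssim\lambda\lesssim R^{-3}\log^4k,
$$
where $\nu=-\nabla d/|\nabla d|$. Moreover $n_j=\nu+O(R^2)$ and $\nabla n_j=\nabla\nu+O(R)$. Let $c_0>0$ be a lower bound for the principal curvatures. For a unit vector $e$ we obtain
$$
\vartheta^{-1}(\nabla Y)e\cdot e\ge c_0-o(1)+\lambda(e\cdot\nu)^2-O(R^{-1}\log^4k)|e\cdot\nu|\ge c_0/2.
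$$
Hence, on the whole domain,
\begin{equation}\label{mono}
\nabla Y+(\nabla Y)^t\ge c_0\vartheta-\negl.
\end{equation}

{\em Step 2.} By (\ref{pull}) and (\ref{mono}), up to negligible terms, $-\im{\sf a}\ge c_0t\vartheta/2$ and ${\sf q}=o(t\vartheta)$. In the dilated variables we also have $\nabla\vartheta=o(\vartheta)$. Thus, up to errors $\negl\|u\|^2_{W^{1,2}}$,
\begin{align*}
-\im\ip{(E-z)u}u&\ge\im z\,\|u\|^2+\frac{c_0t}2\int\vartheta|\nabla u|^2-o(t)\int\vartheta|u|^2,\\
-\re\ip{(E-z)u}{\vartheta u}&\ge\frac12\int\vartheta|u|^2-2\int\vartheta|\nabla u|^2.
\end{align*}
We add $c_0t/4$ times the second inequality to the first. Since $\|u\|_{W^{1,2}}\lesssim\|u\|+\|(E-z)u\|$, it follows that
$$
\im z\,\|u\|^2+t\int\vartheta|u|^2\lesssim\|(E-z)u\|\,\|u\|.
$$
As $E-z$ has Fredholm index zero, this proves $(i)$.

{\em Step 3.} Let $\im g_j=1$, and let $(E-z)u$ be supported in $kU'$. On the set $\{|x-x_j|\le3R,\ d\le3R^3/4\}$ we have $\vartheta\gtrsim1$. Let $\chi,\tilde\chi$ be cut-off functions at scale $R^3$ supported in this set, with $\tilde\chi=1$ on the support of $\chi$. Step 2 applied to $\chi u$ gives
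$$
\|\chi u\|_{W^{1,2}}\lesssim R^{-r}\|[E,\chi]u\|\lesssim(kR^{r+3})^{-1}\|\tilde\chi u\|_{W^{1,2}}.
$$
By (\ref{param}) and iteration, $1_{kU}(E-z)^{-1}1_{kU'}$ is negligible. Since $E$ equals its transpose, $(ii)$ follows. \hfill$\Box$

\section{Estimates for the resolvent}\label{resolvent}

We separate short and long times by means of the functions
$$
\Theta_z(\lambda)=\Big(\frac{z-z_*}{\lambda-z_*}\Big)^N,\qquad K_z(\lambda)=\frac{1-\Theta_z(\lambda)}{\lambda-z}=\sum_{j=1}^N\frac{(z-z_*)^{j-1}}{(\lambda-z_*)^j}.
$$
Our aim is to show that $(H-z)^{-1}$ is close to $K_1(H)$ between small boundary balls. We begin with three deterministic lemmas, in which $g$ is real.

Near a given boundary point we write $k\Phi^\flat(\Omega)$ as $\{x_N>h(x')\}$, with $h(0)=0$ and $\nabla h(0)=0$, and we cut $h$ off at $|x'|\asymp k\mu$. By (\ref{smooth}),
$$
|\nabla h|\lesssim\mu,\qquad|\partial^\alpha h|\lesssim k^{-1}\mu^{|\alpha|-2},\quad|\alpha|\ge2.
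$$
Flattening the graph gives the Dirichlet operator
$$
\hat H=\sum_{i<N}(D_i-h_{x_i}D_N)^2+D_N^2
$$
on the half-space, where $D=(D',D_N)=-i\nabla$. By the Combes--Thomas estimate, resolvents at $z_*$ decay exponentially at a rate $\gtrsim\omega$. Since $\omega k\mu=1/\mu$, we may replace $H^\flat$ by $\hat H$ in $\Theta_z$ and $K_z$, with negligible error, when these act on functions supported in $|x|\le k^{1/2}$.

Let $B=(\hat H+1)^{-1}$. Commuting the quadratic form of $\hat H$ with $x'$ and $D'$ gives
\begin{gather}
\|{\rm ad}_{x'}^\alpha B\|\lesssim1,\qquad\|{\rm ad}_{x'}^\alpha{\rm ad}_{D'}^\beta B\|\lesssim k^{-1}\mu^{|\beta|-1}\quad(\beta\ne0),\label{ad}\\
i[x_i,B]=2B(D_i-h_{x_i}D_N)B=2B^2D_i+O(\mu).\label{vel}
\end{gather}
With $b_*=(1+z_*)^{-1}$ we have $-\im b_*\asymp\omega$ and
\begin{equation}\label{time}
(\hat H-z_*)^{-j}=\frac{(ib_*B)^j}{(j-1)!}\int_0^\infty T^{j-1}e^{iT(B-b_*)}dT.
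\end{equation}
We fix a smooth function $\chi_0$, supported in $]1/3,1[$ and equal to $1$ near $1/2$. Then
\begin{equation}\label{hf}
\chi_0(B)1_{|D'|\ge2}=\negl.
\end{equation}
Indeed, write $\chi_0=\chi_0\tilde\chi_0^{\,n}$, with $\tilde\chi_0$ also supported in $]1/3,1[$ and $n$ arbitrary. By (\ref{ad}), each factor changes the frequency $D'$ by at most $\mu^{1/2}$, up to a negligible error. Each factor is also $O(\mu)$ on $|D'|\ge3/2$, because it vanishes there when $h=0$.

\begin{lemma}\label{beam}
Let $1\le T\le k\mu$, $\theta=\max\{\mu,T^{-1/4}\}$, $0\le b\le1$ and $|\xi|\le4$. Let $\chi_1,\chi_2$ lie in bounded sets of test functions, and let $a$ be a unit vector supported in $|x'|\lesssim\theta T$. Then the function
$$
u(t)=e^{itB}\chi_1\Big(\frac{B-b}\theta\Big)\chi_2\Big(\frac{D'-\xi}\theta\Big)a
$$
satisfies $\|(x'-2Tb^2\xi)^\alpha(D'-\xi)^\beta u(T)\|\lesssim(\theta T)^{|\alpha|}\theta^{|\beta|}$ for all $\alpha,\beta$.
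\end{lemma}
{\em Proof.} Put $W=T^{-|\alpha|}(x'-2tb^2\xi)^\alpha(D'-\xi)^\beta$, $|W|=|\alpha|+|\beta|$ and $u_j=(B-b)^ju$. We prove that
$$\|Wu_j(t)\|\lesssim\theta^{|W|+j},\qquad0\le t\le T,\quad j\ge0,$$
by induction on $(|\alpha|,|\beta|)$ in lexicographic order. At $t=0$ the bound holds, because by (\ref{ad}) each commutation of $x_i/T$ or $D_i$ with one of the two cut-offs costs a factor $\lesssim\mu+(\theta T)^{-1}\lesssim\theta$. Next,
$$(\partial_t-iB)Wu_j=(\partial_tW+i[W,B])u_j,$$
and it suffices to bound the right-hand side by $T^{-1}\theta^{|W|+j}$.

The operator $[W,B]$ is a sum of terms $B'W'$, where $B'$ is the iterated commutator of $B$ with $n\ge1$ of the factors of $W$, and $W'$ is the product of the others. By (\ref{ad}), $\|B'\|\lesssim T^{-1}\theta^n$ unless $B'=T^{-1}[x_i,B]$. These exceptional terms combine with $\partial_tW$ to give multiples of $T^{-1}(i[x_i,B]-2b^2\xi_i)W'u_j$. By (\ref{vel}) their norms are
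$$
\lesssim T^{-1}\big(\|(D_i-\xi_i)W'u_j\|+\|(B-b)W'u_j\|+\mu\|W'u_j\|\big).
$$
We commute $D_i-\xi_i$ and $B-b$ to the right, and use $T^{-1}\le\theta^2$. Since $W'$ has fewer factors containing $x'$ than $W$, the induction hypothesis gives the required bound. \hfill$\Box$\\

We now construct an approximate solution of $(H^\flat-z)w=a$. Let $\chi$ be a cut-off function of $d/R^3$, equal to $0$ for $d\le R^3/4$ and to $1$ for $d\ge R^3/2$. Let $G^0$ be the resolvent at $z$ of the Laplacian on $\R^N$, pulled back by $\Phi^\flat$. We put
$$
v=\Theta_z(H^\flat)a,\qquad w=K_z(H^\flat)a+\chi G^0\chi v,\qquad f=(1-\chi^2)v-[H^\flat,\chi]G^0\chi v.
$$
Then $f$ is supported in the layer $d\le R^3/2$, and
\begin{equation}\label{parametrix}
(H^\flat-z)w=a-f,\qquad\|w\|_{W^{2,2}}+\|f\|\le k^C\|a\|.
\end{equation}
Here we used the classical bound $O(k)$ for the free resolvent restricted to a ball of radius $O(k)$. The next lemma is the main point at which the dimension enters.

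\begin{lemma}\label{flat}
Let {\rm(A)} be satisfied, and let $a$ be a unit vector supported in a boundary ball of radius $O(k^{\delta/20})$. Then $\|v\|_{L^2(U)}+\|f\|_{L^2(U)}\le\mu^{N/5}$ for every ball $U$ of radius $O(kR)$.
\end{lemma}
{\em Proof.} By Caccioppoli's inequality it suffices to estimate $v$ and $G^0\chi v$ on $2U$. Note that $\|G^0\|\le\sigma^{-5/2}$. We represent $v$ by (\ref{time}) with $j=N$. With an error $O(\mu^N)$ we may restrict $T$ to $[k\mu^3,k\mu]$ and insert a cut-off $\chi_1((B-1/2)/\mu)$. We decompose $a$ by a partition of unity $\chi_2((D'-\xi)/\mu)$, $\xi\in\mu{\bf Z}^{N-1}$. By (\ref{hf}) we may keep only the terms with $|\xi|\le3$. Thus $v$ is a superposition of functions $u=u(T)$ as in Lemma~\ref{beam}, with $\theta=\mu$ and $b=1/2$.

We return to the Euclidean coordinates, where we may suppose that $\chi$ has been cut off outside the chart. In these coordinates $D_i$ corresponds to $D_i-h_{x_i}D_N$. All derivatives of $\chi u$ are bounded in $L^2$, by the spectral localization of $u$ and interior regularity. Also $|\partial^\alpha\chi|\lesssim\mu^{|\alpha|}$ and $|\partial^\alpha h_{x_i}|\lesssim\mu^{|\alpha|+1}$. By the Cauchy--Schwarz inequality, $\chi u$ therefore satisfies the bounds of Lemma~\ref{beam} in the Euclidean coordinates too. Since $x'e^{it\Delta}=e^{it\Delta}(x'+2tD')$, we get
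$$
\|(x'-\lambda\xi)^\alpha e^{it\Delta}\chi u\|\lesssim(\mu\lambda)^{|\alpha|},\qquad\lambda=T/2+2t,\quad t\ge0.
$$
The free resolvent equals $i\int_0^\infty e^{itz}e^{it\Delta}dt$. Hence $u$ and $G^0\chi u$ are negligible outside the union of the sets $\{|x'-\lambda\xi|\le\mu^{1/2}\lambda\}$, $\lambda\ge k\mu^3/2$.

Since $kR=k\mu^4$, this union meets $2U$ only if $\xi$ lies within $O(\mu^{1/2})$ of a line which depends only on $U$. These $\xi$ fill a set of measure $O(\mu^{(N-2)/2})$. By the size of the support of $a$, the corresponding part of $a$ has norm $O(\mu^{(N-2)/4-N/40})$. The lemma follows by (\ref{param}). \hfill$\Box$

\begin{lemma}\label{half}
Let $U$ be a boundary ball of fixed radius. In Euclidean coordinates adapted to the tangent plane at its centre, the operators $1_UK_1(H)1_U$ are uniformly bounded. As $k\to\infty$ they converge weakly to $1_U(-\Delta_+-1-i0)^{-1}1_U$, where $\Delta_+$ is the Dirichlet Laplacian on the half-space. The convergence is uniform in the centre and in the realization.
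\end{lemma}
{\em Proof.} Since $K_1(H)-K_1(H^\flat)=O(k^C\sigma)$, it suffices to consider $K_1(\hat H)$. The operator $B$ converges in norm to $(1-\Delta_+)^{-1}$, and this settles the term $(1-\chi_0(B))K_1(\hat H)$. For the other term we claim that
\begin{equation}\label{decay}
\|1_UB^j\chi_0(B)e^{iTB}1_U\|\lesssim\theta^{(N-1)/4}\le T^{-2},\qquad1\le T\le k\mu,
\end{equation}
with $\theta$ as in Lemma~\ref{beam}. Indeed, the part of a unit vector in $L^2(U)$ with $|D'|\lesssim\theta^{1/2}$ has norm $O(\theta^{(N-1)/4})$. We decompose the rest in $B$ and in $D'$ at scale $\theta$, using (\ref{hf}). By Lemma~\ref{beam}, each piece is $O(\theta^\infty)$ on $U$ at time $T$. This proves (\ref{decay}).

In (\ref{time}) the range $T>k\mu$ is negligible. By (\ref{decay}), the terms of $K_1$ with $j\ge2$ tend to zero, and the term $j=1$ has the stated limit by dominated convergence. \hfill$\Box$

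\begin{theorem}\label{local}
{\bf(local law)} Let {\rm(A)} be satisfied, and let $K_1$ be defined with $\delta=\delta_2$. Then w.o.p.\ the following bounds hold for all boundary balls $U,U'$ of radius $k^{1/N}$:
\begin{itemize}
\item[(i)] $\|1_U(H-1-i\eta)^{-1}1_U\|\le k^C$ for $\eta\ge\sigma^{5/2}$;
\item[(ii)] $\|1_{U'}((H-z)^{-1}-K_1(H))1_U\|\le\sigma^{1/5}$ for $|z-1|\le2\sigma$, $\im z\ge\sigma^{5/2}$.
\end{itemize}
This remains true if $\Xi^\sharp$ is replaced by a centred Gaussian field of smaller covariance which is independent of $\Xi^\flat$.
\end{theorem}
{\em Proof.} By a union bound over polynomially fine nets, we may fix $z$ and the balls. We write $G=(H-z)^{-1}$. In the first two steps $\delta$ is either $\delta_1$ or $\delta_2$, and the balls have radius $\varrho$, where $k^{1/N}\le\varrho\lesssim k^{\delta/20}$.

{\em Step 1.} Let $a,b$ be fixed unit vectors supported in $2U$, $2U'$. We prove that w.o.p.
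\begin{equation}\label{dephase}
|\ip{Gf}b|\le\mu^{N/11}.
\end{equation}
We condition also on $\Xi^\sharp$, so that only the truncated Gaussian variables $g_j$ remain. We partition the layer $d\le R^3/2$ into sets $U_j\subset\{|x-x_j|\le2R\}$, and write
$$F=\ip{Gf}b=\sum_jF_j,\qquad F_j=\ip{G1_{kU_j}f}b.$$
By Lemma~\ref{flat}, $|F_j|\le\kappa:=\sigma^{-3}\mu^{N/5}$ for all real $g$. The supports of the $\vartheta_j$ have bounded overlap, so $\Phi\in C^3$ is a Lipschitz function of $g$ for the norm $\max_j|g_j|$. The resolvent identity therefore gives
$$\sum_j|\partial_{g_j}F|\le\sigma^{-9}.$$
(To apply it to $G^0$, extend $\Phi^\flat$ to a diffeomorphism of $\R^N$.)

On the rectangle of Lemma~\ref{absorb}, $f$ is a holomorphic function of $g_j$ of size $k^{O(1)}$. For $v$ this follows from Lemma~\ref{absorb}$(i)$. The kernel of $G^0$ is, up to Jacobians, the outgoing fundamental solution evaluated at the complexified distance between the two image points. By (\ref{mono}) and convexity, the imaginary part of this distance is at least $-\negl$. Hence the kernel and its gradient have the usual integrable singularities and no exponential growth.

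Let $\E_j$ be the expectation in $g_j$. In $\E_jF_j$ we move the contour to $\im g_j=1$. The vertical sides contribute negligibly, because of the Gaussian density. By Lemma~\ref{absorb}$(ii)$, $\E_jF_j$ is negligible except for the $O(1)$ indices such that $kx_j$ is within $3kR$ of $2U'$. Thus $|\sum_j\E_jF_j|\lesssim\kappa$.

We may treat real and imaginary parts separately. The function
$$
p_j=e^{g_j^2/2}\int_{g_j}^{\log k}(F_j-\E_jF_j)|_{g_j=t}\,e^{-t^2/2}dt
$$
vanishes at $g_j=\pm\log k$, is $O(\kappa)$, and satisfies $F_j-\E_jF_j=g_jp_j-\partial_{g_j}p_j$. Integration by parts gives, for each $n$,
$$
\E F^{2n}=\E\Big[F^{2n-1}\sum_j\E_jF_j\Big]+(2n-1)\E\Big[F^{2n-2}\sum_jp_j\partial_{g_j}F\Big]\lesssim\kappa\E|F|^{2n-1}+\kappa\sigma^{-9}\E F^{2n-2}.
$$
Hence $\E F^{2n}\lesssim(\kappa\sigma^{-9})^n$. Markov's inequality and (\ref{param}) yield (\ref{dephase}).

{\em Step 2.} Let ${\cal R}=G-K_z(H)$. Since $\chi b=0$, (\ref{parametrix}) gives
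\begin{equation}\label{ident}
\ip{{\cal R}a}b=\ip{Gf}b-\ip{GVw}b+\ip{(K_z(H^\flat)-K_z(H))a}b,
\end{equation}
and the last operator has norm at most $k^C\sigma$.

Take a grid of mesh $k^{-1/N}$. Let $\Pi$, $\Pi'$ be the orthogonal projectors of $L^2(k\Omega)$ onto the spans of the characteristic functions of the cubes contained in $2U$, $2U'$. Their ranks are $O(k\varrho^N)$. Let $U_t$ be the ball of radius $t$ concentric with $U$. For $u$ in the domain of $H$, extended by zero, the inequalities of Poincar\'e and Caccioppoli give
$$
\|u\|_{L^2(U_t)}\lesssim\|\Pi u\|+k^{-1/N}\big(\|u\|_{L^2(U_{t+2})}+\|(H-z)u\|_{L^2(U_{t+2})}\big).
$$
We iterate this a large fixed number of times, and apply the result to ${\cal R}$ and then to its adjoint. By Lemma~\ref{flat}, the operator $(H-z){\cal R}=\Theta_z(H)$ has norm at most $k^C\sigma$ between $2U$ and $2U'$. Therefore
\begin{equation}\label{finite}
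\|1_{U'}{\cal R}1_U\|\lesssim\|\Pi'{\cal R}\Pi\|+k^C\sigma.
\end{equation}
We apply (\ref{dephase}) to all pairs of normalized characteristic functions of cubes. Since $k\varrho^N\mu^{N/11}\le\sigma$, the first term in (\ref{ident}) contributes $O(\sigma)$ to $\|\Pi'{\cal R}\Pi\|$.

{\em Step 3.} We take $\delta=\delta_1$ and $z=1+i\eta$, $\sigma\le\eta\le k^{-2}$. Then $\|GVw\|\le k^C\|a\|$ and $\|K_z(H)\|\le k^C$. By Step 2, $\|1_UG1_U\|\le k^C$ for boundary balls of radius $O(k^{\delta_2})$. This proves $(i)$ for $\eta\ge\sigma$, the case $\eta>k^{-2}$ being trivial. Since $\eta G^*G=\im G$, we also have for these balls
\begin{equation}\label{weak}
\|(H-1-i\sigma)^{-1}1_U\|\le k^C\sigma^{-1/2}.
\end{equation}

{\em Step 4.} We now take $\delta=\delta_2$ and $\varrho\asymp k^{1/N}$, and put $G^\flat=(H^\flat-1-i\sigma)^{-1}$. As $\|G^\flat V\|\le k^C$, estimate (\ref{weak}) holds w.o.p.\ for $G^\flat$. Both $G^\flat$ and $w$ are independent of $\Xi^\sharp$, and we condition on them. We have $V=V'[\varphi\Xi^\sharp]+O(k^C\sigma^2)$, where $V'[Y]$ is a differential operator which depends linearly and locally on $Y$.

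Let $\tilde\Xi$ be the field (\ref{xi}) with $k\mu+|q|$ in place of $1+|q|$. Its covariance dominates that of $\Xi^\sharp$ up to a constant. Its Cameron--Martin norm is a Sobolev norm at scale $(k\mu)^{-1}$, so the dual norm satisfies $\|\cdot\|^2\lesssim\sum_i\|\varphi_i\,\cdot\|^2$. Applying this to each coordinate of $G^\flat V'[\varphi\,\cdot]w$ in an orthonormal basis, we find
$$
\E\|G^\flat V'[\varphi\Xi^\sharp]w\|^2\lesssim\sum_i\E\|G^\flat V'[\varphi\varphi_i\tilde\Xi]w\|^2\le k^C\sigma^{-1}\sigma^2\|w\|^2_{W^{2,2}}.
$$
In the last step we used (\ref{weak}), since the dilated support of $\varphi\varphi_i$ lies in a boundary ball of radius $O(k^{\delta_2})$. By Gaussian concentration, $\|G^\flat Vw\|\le k^C\sigma^{1/2}$ w.o.p.

Let $z$ be as in $(ii)$. From $G=G^\flat+G(z-1-i\sigma-V)G^\flat$ and (\ref{ident}) we get
$$
|\ip{{\cal R}a}b|\le k^C\sigma^{1/2}(1+\sigma\|G^*b\|).
$$
Taking $a=b$ gives $\im z\,\|G^*b\|^2=\im\ip{Gb}b\le k^C(1+\sigma^{3/2}\|G^*b\|)$, so that $\|G^*b\|\le k^C\sigma^{-5/4}$. Hence $|\ip{{\cal R}a}b|\le k^C\sigma^{1/4}$. The ranks of $\Pi,\Pi'$ are now $O(k^2)$, and $K_z(H)-K_1(H)=O(k^C\sigma)$. Thus (\ref{finite}) proves $(ii)$, and with it the remaining case of $(i)$.

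Of $\Xi^\sharp$ we have used only that it is Gaussian, centred and independent of $\Xi^\flat$, together with an upper bound for its covariance. \hfill$\Box$

\section{Reduction to a Gaussian matrix}\label{matrix}

From now on $\delta=\delta_2$, and we use a new splitting of $\Xi$. Let $\ell=(\log k)^{-2}$, and let $I$ be a maximal $\ell/k$-separated subset of $\partial\Omega$. For $y\in I$ we put
$$
Y_y(x)=\frac\alpha k\,\zeta\big(9k^2|x-y|^2/\ell^2\big)\,\nu(y),
$$
where $\nu$ is the outer normal and $\alpha$ is a small constant times $k(\ell/k)^r$. These fields have disjoint supports. We apply (\ref{split}) to $\Xi^\sharp$ and to the projections of the $Y_y$. By Bessel's inequality, the part of $\sum g_yY_y$ with $|q|\le k\mu$ has pointwise variance at most $k^C\mu^N$. Hence w.o.p.
$$
\phi=\phi'+\sum_{y\in I}g_yY_y+O(\sigma^{10})\quad{\rm in}\ C^{10},
$$
where $\phi'$ is independent of the $g_y$. Theorem~\ref{local} applies to both $\phi$ and $\phi'$. We condition on $\phi'$. We may assume that it satisfies the conclusions of that theorem and, by Markov's inequality, that $\phi$ does so with conditional probability at least $1-\sigma$.

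Let $H_0$ be the Dirichlet Laplacian on $\cO=k\phi'(\Omega)$, and identify $I$ with its image in $\partial\cO$. Now $H$ denotes the Dirichlet Laplacian on $k\phi(\Omega)$, pulled back unitarily to $L^2(\cO)$. Then, w.o.p.\ and as forms on $W^{1,2}_0(\cO)$,
\begin{equation}\label{expand}
H=H_0+\sum_y(g_yV_y+g_y^2W_y)+O(k^C\sigma^3).
\end{equation}
Here $V_y$, $W_y$ are real symmetric second order operators with coefficients $O(k^C\sigma)$, $O(k^C\sigma^2)$, supported in the image of the support of $Y_y$. The normal displacement of $\partial\cO$ produced by $Y_y$ is $\alpha h_y$, where $0\le h_y\le1$ and $\int h_y\asymp\ell^{N-1}$. We set
\begin{gather*}
\gamma=\alpha^2\ell^{N-1}/k,\qquad\eta=\gamma/k,\qquad\eta_1=k^{C_1}\sigma^2,\qquad\Lambda=(|H_0-1|+\eta_1)^{1/2},\\
P=1_{|H_0-1|\le\sigma^{1/4}},\qquad Q=1_{H_0\le\sigma^{-2}},\qquad\Gamma u=\partial_\nu Pu|_{\partial\cO},
\end{gather*}
where the absolute constant $C_1$ is chosen in Lemma~\ref{gauss}. Note that $\sigma^2\le\gamma\le k\sigma^2$. For an operator $O$ we denote by $\hat O(x,y)$ the kernel of $\Gamma O\Gamma^*$. We write $1_y$ for the characteristic function of the unit ball centred at $y$.

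\begin{definition}
A bounded operator $T\ge0$ is admissible if $\|(H_0-1)T^{1/2}\|\le\sigma^{1/2}$ and $\|1_U(T-\im K_1(H_0))1_U\|\le\sigma^c$ for all boundary balls $U$ of any fixed radius.
\end{definition}

\begin{lemma}\label{trace}
Let {\rm(A)} be satisfied.
\begin{itemize}
\item[(i)] We have $\|\Gamma u\|^2\asymp k^{-1}\|Pu\|^2$ and $\|\nabla\Gamma u\|^2\lesssim k^{-1}\|Pu\|^2$.
\item[(ii)] If $T$ is admissible, then $|\hat T|\lesssim1$, and $\hat T(x,y)=\rho_0(|x-y|)+o(1)$ uniformly for $|x-y|\lesssim1$, where
$$\rho_0(t)=(2\pi)^{1-N}\int_{\xi\in\R^{N-1},\,|\xi|<1}e^{it\xi_1}\sqrt{1-|\xi|^2}\,d\xi.$$
\item[(iii)] We have $\|1_y\Lambda^{-1}\|\le k^C$ and $\|V_yP\Lambda^{-1}\|_{HS}\le k^C\sigma$, with $C$ independent of $C_1$.
\item[(iv)] We have $\sum_y\|\Lambda^{-1}(PV_yP+\alpha\Gamma^*h_y\Gamma)u\|^2\le k^C\sigma^{9/4}\|u\|^2$.
\end{itemize}
\end{lemma}
{\em Proof.} $(i)$ We argue as Hassell and Tao~\cite{ht}. Choose the origin so that $x\cdot\nu\asymp k$. For $u=Pu$, Rellich's identity gives $\int x\cdot\nu|\partial_\nu u|^2=(2+o(1))\|u\|^2$. For any $v$ in the domain of $H_0$ it gives
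$$\|\partial_\nu v\|^2\lesssim k^{-1}\|v\|_{W^{1,2}}^2+\|(H_0-1)v\|\,\|v\|_{W^{1,2}}.$$
The second bound follows by taking $v=Z\cdot\nabla u$, where $Z$ runs through finitely many dilated vector fields tangent to the boundary, whose derivatives are $O(1/k)$.

$(ii)$ Let $U$ be a boundary ball of fixed radius. Local elliptic estimates, applied to $Pu$ and to the functions $(H_0-1)^jPu$, give
\begin{equation}\label{elliptic}
\|Pu\|_{C^3(U)}\lesssim\|Pu\|_{L^2(2U)}+\|(H_0-1)Pu\|\lesssim\|u\|_{L^2(2U)}+\sigma^{-1/4}\|(H_0-1)u\|.
\end{equation}
Using this in each variable, we get
\begin{equation}\label{kernel}
|\hat O(x,y)|\lesssim\max\|E_xOE_y\|,\qquad E_x\in\{1_x,\ \sigma^{-1/4}(H_0-1)\}.
\end{equation}
By Lemma~\ref{half}, $\|1_{2U}T^{1/2}\|\lesssim1$. Hence $|\hat T|\lesssim1$, and the kernel of $PTP$ is bounded on $U\times U$ together with three derivatives in each variable. By the same lemma this kernel converges weakly to that of $\im(-\Delta_+-1-i0)^{-1}$. By compactness it converges with two derivatives in each variable. The mixed normal derivative of the limit on the boundary is $\rho_0(|x-y|)$.

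$(iii)$ The operator $\Lambda^{-2}$ is bounded by a constant times $1+\sum_j\im(H_0-1-i2^j\eta_1)^{-1}$, where $0\le j\lesssim\log k$. Theorem~\ref{local}$(i)$ gives the first bound. By the first inequality in (\ref{elliptic}), $P\Lambda^{-1}$ then maps $L^2$ into $C^3$ near $y$ with norm at most $k^C$. This gives the second bound.

$(iv)$ Let $Y$ be the dilated displacement field, and let ${\cal D}=Y\cdot\nabla+\frac12{\rm div}\,Y$. As a differential operator $V_y=[{\cal D},-\Delta]$. Green's formula gives Hadamard's formula in the form
$$
PV_yP+\alpha\Gamma^*h_y\Gamma=-({\cal D}P)^*(H_0-1)P-P(H_0-1){\cal D}P.
$$
For the first term we use $\|{\cal D}P\Lambda^{-1}\|\le k^C\sigma$, which follows as in $(iii)$. For the second we use $\|\Lambda^{-1}P(H_0-1)\|\le\sigma^{1/8}$. Summation over the disjoint supports completes the proof. \hfill$\Box$\\

We now define
$$
\tilde V_y=PV_yQ+QV_yP-PV_yP,\qquad H_1=H_0+\sum_yPW_yP,\qquad X=\Lambda^{-1}\Big(H_1-1+\sum_yg_y\tilde V_y\Big)\Lambda^{-1}.
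$$
On the range of $Q$, which has dimension $k^{O(1)}$, $X$ is a Gaussian matrix. On its orthogonal complement $X=(H_0-1)\Lambda^{-2}$. By Lemma~\ref{trace}$(iii)$ and the disjointness of the supports,
\begin{equation}\label{var}
\sum_y\big(\|\tilde V_yu\|^2+\|\Lambda^{-1}\tilde V_yu\|^2\big)\le k^C\sigma^2\|u\|^2,
\end{equation}
with $C$ independent of $C_1$.

\begin{lemma}\label{gauss}
Let {\rm(A)} be satisfied and let $C_1$ be large enough.
\begin{itemize}
\item[(i)] W.o.p.\ $\|X-\Lambda^{-1}(H-1)\Lambda^{-1}\|\le\sigma^{1/2}$ and $\|X-(H_0-1)\Lambda^{-2}\|\le1/k$. The second bound also holds for $X_{\rm free}$.
\item[(ii)] We can write $X=X'+X''$, where $X''$ is linear in $g$, $s(X'')\le\sigma^c$ and $v(X')\le\sigma^c$.
\end{itemize}
\end{lemma}
{\em Proof.} $(i)$ By (\ref{var}), we can choose $C_1$ so that $s(X)\le k^{-2}$ and $\|H_1-H_0\|\le k^{-2}\eta_1$. The second bound then follows from (\ref{nck}).

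As maps from $L^2$ to $W^{1,2}$, the operators $\Lambda^{-1}$ and $(1-P)\Lambda^{-1}$ have norms $O(\sigma^{-1})$ and $O(\sigma^{-1/8})$. Also $\|(1-Q)\Lambda^{-1}\|\lesssim\sigma$. Hence, after multiplication by $\Lambda^{-1}$ on both sides, the following terms in (\ref{expand}) are $O(k^C\sigma^{3/4})$: the remainder, the blocks of $\sum g_yV_y$ omitted from $\tilde V_y$, and all blocks of $\sum g_y^2W_y$ other than $\sum g_y^2PW_yP$. Finally, $\sum(g_y^2-1)\Lambda^{-1}PW_yP\Lambda^{-1}$ is $O(k^C\sigma)$, by (\ref{nck}) and the analogue of (\ref{var}) for $W_y$.

$(ii)$ Let $\eta_2=\sigma^{1.99}$ and $P_2=1_{|H_0-1|\le\eta_2}$. By Lemma~\ref{trace}$(iii)$ and disjointness,
$$
\Big\|\Lambda^{-1}(1-P_2)\sum t_yV_yP\Lambda^{-1}\Big\|_{HS}^2\le k^C\sigma^2\eta_2^{-1}|t|^2.
$$
So all blocks of $X$ other than $P_2XP_2$ may be included in $X'$. In that block we replace $V_y$ by $-\alpha\Gamma^*h_y\Gamma$. By Lemma~\ref{trace}$(iv)$, the error may be included in $X''$.

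Let $T_1=\im(H_0-1-i\sigma)^{-1}$ and $T_2=\im(H_0-1-i\eta_2)^{-1}$. By Theorem~\ref{local} and (\ref{kernel}), both are admissible and $|\hat T_1-\hat T_2|\lesssim\sigma^{1/5}$. Also $\int\hat T_i(x,y)^2dy\lesssim\|T_i\|$. Therefore
$$
\int\hat T_2(x,y)^4dy\lesssim\int\hat T_2^2\,(\hat T_1^2+\sigma^{2/5})\,dy\lesssim\sigma^{-1}+\sigma^{2/5}/\eta_2\lesssim\sigma^{2/5}/\eta_2.
$$
Put $Z_y=T_2^{1/2}\Gamma^*h_y\Gamma T_2^{1/2}$. The Gram matrix ${\cal G}_{xy}={\rm Tr}\,Z_xZ_y=\iint h_x(s)h_y(t)\hat T_2(s,t)^2$ thus satisfies $\sum_y{\cal G}_{xy}^2\lesssim\sigma^{2/5}/\eta_2$. Let ${\cal E}$ be its spectral projector for the eigenvalues larger than $\kappa=\sigma^{1/10}/\eta_2$. Then
$$\sum_y{\cal E}_{xy}^2={\cal E}_{xx}\le\kappa^{-2}({\cal G}^2)_{xx}\lesssim\sigma^{1/5}\eta_2.$$

By construction, $\sum(g-{\cal E}g)_yZ_y$ has $v^2\le\kappa$. For $\sum({\cal E}g)_yZ_y$ we have $s^2=\|T_2^{1/2}\Gamma^*O\Gamma T_2^{1/2}\|$, where $O$ has kernel $\sum{\cal E}_{xy}h_x(s)h_y(t)\hat T_2(s,t)$. By Schur's test and the Cauchy--Schwarz inequality, $\|O\|\lesssim(\sigma^{1/5}\eta_2)^{1/2}\eta_2^{-1/2}$. Hence $s^2\lesssim\kappa$.

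Finally, $P_2\Lambda^{-1}$ is $T_2^{1/2}$ times an operator of norm $O((\eta_2/\eta_1)^{1/2})$, and $\alpha^2(\eta_2/\eta_1)^2\kappa\le k^C\sigma^{0.09}$. We include the first sum in $X'$ and the second in $X''$. \hfill$\Box$

\section{Estimates for the boundary values of eigenfunctions}\label{boundary}

We first study the free counterpart of $H$, namely
$$
{\bf H}=H_1+L+L^*,\qquad L=\sum_y\tilde V_y\otimes{\sf l}_y,
$$
for which $X_{\rm free}=\Lambda^{-1}({\bf H}-1)\Lambda^{-1}$. We put $\cS(O)=L^*OL=\sum\tilde V_yO\tilde V_y$ and $M(z)=\E_0({\bf H}-z)^{-1}$. The operator $M(z)$ equals its transpose, and the Schur complement formula gives the Dyson equation
\begin{equation}\label{dyson}
M(z)^{-1}=H_1-z-\cS(M(z)).
\end{equation}
We write
$$
M=M_+=M(1+i\eta),\qquad M_-=M^*,\qquad T=\im M,\qquad\Sigma=\eta+\cS(T),\qquad S_\pm=-M_\pm L.
$$
By (\ref{dyson}), $T=M\Sigma M^*=M^*\Sigma M$. We also set
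$$
b_y=\Big(\int h_y\Big)^{-1/2}\Gamma^*h_y,\qquad L_1=-\alpha\sum_yb_yb_y^*\otimes{\sf l}_y,\qquad m_{xy}=\alpha\ip{Mb_y}{b_x},
$$
and $\rho=\alpha\ell^{N-1}$, $p_y=\im m_{yy}/\rho$. By Lemma~\ref{trace}$(i)$ and Poincar\'e's inequality at scale $\ell$,
\begin{equation}\label{frame}
\sum_y|\ip u{b_y}|^2\asymp k^{-1}\|Pu\|^2.
\end{equation}

\begin{lemma}\label{mlemma}
Let {\rm(A)} be satisfied.
\begin{itemize}
\item[(i)] The operator $T$ is admissible. In particular $p_y\asymp1$.
\item[(ii)] We have $\|T\|\lesssim1/\gamma$, $\|S_\pm\|\le k^C$, $\|S_\pm P\|\lesssim1$, $\|(1-P)S_\pm\|\le\sigma^{1/2}$, and
$$\|S_\pm P+M_\pm L_1\|\lesssim\ell,\qquad\|S_\pm u\|^2\lesssim\gamma^{-1}\ip{\Sigma u}u+k^C\sigma\|u\|^2.$$
\item[(iii)] We have $\sum_wm_{xw}\overline{m_{yw}}\,p_w=\im m_{xy}/\rho+O(\ell)$.
\item[(iv)] We have $\|Tb_x\|^2\gtrsim\ell^{N-1}/\gamma$ and $\sum_y(\im m_{xy})^2\gtrsim1$.
\end{itemize}
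\end{lemma}
{\em Proof.} $(i)$ By Lemma~\ref{gauss}$(i)$, $\Lambda({\bf H}-1-i\eta_1)^{-1}\Lambda$ has norm $O(1)$. The resolvent identity gives
\begin{equation}\label{weight}
\|\Lambda({\bf H}-z)^{-1}\Lambda\|\le k^C,\qquad|z-1-i\eta|\le\eta/2,
\end{equation}
and w.o.p.\ the same holds for $H$. We apply (\ref{bbh2}) to $X'$, with $Y=(z-1)\Lambda^{-2}+i\sigma^{c'}$ and a small absolute constant $c'>0$. By (\ref{nck}), Lemma~\ref{gauss} and (\ref{weight}), we find that $\Lambda M(z)\Lambda$ differs by at most $\sigma^c$ from the mean of $\Lambda(H-z)^{-1}\Lambda$ over the event on which the above bounds and Theorem~\ref{local} hold. Since $\|1_U\Lambda^{-1}\|\le k^C$ and $K_1(H)-K_1(H_0)=O(k^C\sigma)$, it follows that
\begin{equation}\label{mlocal}
\|1_U(M(z)-K_1(H_0))1_U\|\le\sigma^c.
\end{equation}
By (\ref{var}) and (\ref{weight}), $\cS(M)$ and $\Sigma$ are $O(k^C\sigma^2)$. Hence (\ref{dyson}) gives
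\begin{equation}\label{out}
\|(H_0-1)M_\pm\|\le k^C,\qquad\|(1-P)M_\pm\|\le k^C\sigma^{-1/4},\qquad\|(H_0-1)T^{1/2}\|\le k^C\sigma.
\end{equation}
So $T$ is admissible, and $\ip{Tb_y}{b_y}=(\rho_0(0)+o(1))\int h_y$ by Lemma~\ref{trace}$(ii)$.

$(ii)$ We claim that
\begin{equation}\label{rankone}
\|T^{1/2}(LP-L_1)\|\lesssim\ell\gamma^{1/2}.
\end{equation}
By (\ref{weight}), (\ref{out}) and Lemma~\ref{trace}$(iv)$, we may replace $\tilde V_yP$ by $-\alpha\Gamma^*h_y\Gamma$, with an error $k^C\sigma^{9/8}$. Now $(\Gamma^*h_y\Gamma-b_yb_y^*)u=\Gamma^*f_y$, where $f_y$ is $h_y$ times the difference between $\Gamma u$ and its mean with weight $h_y$. By Lemma~\ref{trace}$(i)$, $(ii)$,
$$
\alpha^2\sum_y\|T^{1/2}\Gamma^*f_y\|^2\lesssim\alpha^2\sum_y\|f_y\|_{L^1}^2\lesssim\alpha^2\ell^{N+1}\|\nabla\Gamma u\|^2\lesssim\ell^2\gamma\|u\|^2.
$$
This proves (\ref{rankone}). Together with (\ref{frame}) it gives
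\begin{equation}\label{sigma}
P\Sigma P=\alpha\rho\sum_yp_yb_yb_y^*+O(\ell\gamma),\qquad P\Sigma P\asymp\gamma P.
\end{equation}
Since $\ip{Tu}u=\|\Sigma^{1/2}M_\pm u\|^2$, we deduce from (\ref{out}) and (\ref{sigma}) that
\begin{equation}\label{ward}
\gamma\|M_\pm u\|^2+\sigma\|u\|^2\asymp\ip{Tu}u+\sigma\|u\|^2.
\end{equation}
Thus $\|M\|\lesssim1/\gamma$. The bounds for $S_\pm$ follow from (\ref{out})--(\ref{ward}) and $\|L\|\le k^C\sigma$.

$(iii)$ We insert (\ref{sigma}) in $\im m_{xy}=\alpha\ip{\Sigma M^*b_y}{M^*b_x}$. We then use (\ref{out}) and the relation $\|M_\pm b_x\|^2\asymp\ell^{N-1}/\gamma$, which follows from (\ref{ward}).

$(iv)$ Let $M'$ be the derivative of $M(z)$ at $1+i\eta$. By (\ref{mlocal}) and Cauchy's estimate, $\|1_UM'1_U\|\le\sigma^c/\eta$. Since $M'=\E_0({\bf H}-1-i\eta)^{-2}$, we also have
$$|\ip{M'u}v|\le\eta^{-1}\|T^{1/2}u\|\,\|T^{1/2}v\|.$$
Hence $\|\cS(M')\|\le k^C$, and $|\ip{M'b_x}{b_x}|\le\sigma^c/\gamma$ by (\ref{kernel}). Moreover $\tilde V_yP=QV_yP$ and $QM'Q=M'+O(\sigma^4)$, so that $\|P\cS(M')P\|\le\sigma^c$.

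Differentiating (\ref{dyson}) gives $M^2=M'-M\cS(M')M$. By the above and (\ref{out}), $|\ip{M^2b_x}{b_x}|\le\sigma^c/\gamma$. Therefore
$$
4\|Tb_x\|^2=\|Mb_x\|^2+\|M^*b_x\|^2-2\re\ip{M^2b_x}{b_x}\gtrsim\ell^{N-1}/\gamma.
$$
The second bound follows from (\ref{frame}) and (\ref{out}). \hfill$\Box$\\

The next lemma splits an approximate eigenvector of ${\bf H}$ into an outgoing and an incoming wave.

\begin{lemma}\label{waves}
Let $u\in{\rm Ran}\,Q\otimes{\cal F}$ be a unit vector with $\|({\bf H}-1-i\eta)u\|\le2\eta$. Then $u=u_++u_-$, where $\|u_\pm\|\lesssim1$ and $\|u_\pm+M_\pm L_1u_\pm\|\lesssim\ell$.
\end{lemma}
{\em Proof.} By (\ref{dyson}),
$$
{\bf H}-1-i\eta=(1-S_-^*)M^{-1}(1-S_+),\qquad S_-^*\Sigma S_-=\Sigma-\eta.
$$
Define $v$ by $M\Sigma v=(1-S_+)u$, and put $q=v-S_-v$. Then $(1-S_-^*)\Sigma v=({\bf H}-1-i\eta)u$. Expanding $\ip{\Sigma q}q$, we obtain
$$
\ip{\Sigma q}q+\eta\|v\|^2=2\re\ip{({\bf H}-1-i\eta)u}v\le4\eta\|v\|.
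$$
Hence $\|v\|\le4$ and $\ip{\Sigma q}q\le16\eta$. By Lemma~\ref{mlemma}$(ii)$ and $\|M\Sigma^{1/2}\|^2=\|T\|$, the vectors $S_\pm q$ and $M\Sigma q$ are $O(k^{-1/2})$.

We put $u_-=\frac i2S_-v$ and $u_+=u-u_-$. Since $M\Sigma S_-=-TL=\frac i2(S_--S_+)$, we have, up to errors $O(k^{-1/2})$,
\begin{equation}\label{pm}
u_-=S_-u_-,\qquad(1-S_+)u=(S_--S_+)u_-,\qquad u_+=S_+u_+.
\end{equation}
Also $\|(H_0-1)u\|\le k^C\sigma$, so that $(1-P)u$ and $(1-P)u_\pm$ are $O(\sigma^{1/2})$.

It remains to bound $u_-$. The middle relation in (\ref{pm}) and Lemma~\ref{mlemma}$(ii)$ give $\|TL_1u_-\|\lesssim1+\ell\|u_-\|$. On the other hand, $\|TL_1u_-\|\gtrsim\|Pu_-\|$ by Lemma~\ref{mlemma}$(iv)$ and (\ref{frame}). Thus $\|u_\pm\|\lesssim1$, and the lemma follows from (\ref{pm}). \hfill$\Box$

\begin{lemma}\label{corr}
Let $u$ be as in Lemma~\ref{waves}, and put $\psi(x)=k^{1/2}b_x^*u\in{\cal F}$. Let $x\mapsto x^*$ be a map of $I$ into itself with boundedly many preimages of each point. Then
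$$
\sum_{x\in I}\Big|\ip{\psi(x)}{\psi(x^*)}-\frac{\im m_{xx^*}}{\im m_{xx}}\|\psi(x)\|^2\Big|\lesssim\epsilon_k:=(\log k)^{-1/2}.
$$
\end{lemma}
{\em Proof.} {\em Step 1.} Define $\psi_\pm$ from $u_\pm$ in the same way, and put $m^+=m$, $m^-=\overline m$. We write $O_1(t)$ for a function on $I$ whose absolute values have sum $O(t)$. By Lemma~\ref{waves} and (\ref{frame}), $\sum\|\psi_\pm(x)\|^2\lesssim1$ and
$$\sum_x\Big\|\psi_\pm(x)-\sum_wm^\pm_{xw}{\sf l}_w\psi_\pm(w)\Big\|^2\lesssim\ell^2.$$
Fix two signs $\iota,\iota'$, and let $a_w=\ip{\psi_\iota(w)}{\psi_{\iota'}(w)}$. Since the ${\sf l}_w$ are isometries with orthogonal ranges,
\begin{equation}\label{two}
\ip{\psi_\iota(x)}{\psi_{\iota'}(x^*)}=\sum_wm^\iota_{xw}\overline{m^{\iota'}_{x^*w}}\,a_w+O_1(\ell).
\end{equation}
The same holds with $x$ in place of $x^*$.

Let $f_x=|a_x|/p_x$, so that $\sum f_x\lesssim1$. By (\ref{two}) with $x^*=x$ and Lemma~\ref{mlemma}$(iii)$,
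$$\sum_wp_xp_w|m_{xw}|^2(f_x-f_w)\le O_1(\ell).$$
Let $f_0=\ell/|I|$ and $\tilde f_x=\max\{f_x,f_0\}$. We multiply by $\log(\tilde f_x/f_0)$, which lies between $0$ and $O(\log k)$, sum over $x$ and symmetrize. We then use the inequality $(\sqrt s-\sqrt t)^2\le(s-t)(\log s-\log t)$. Replacing $\tilde f$ by $f$ costs $O(\ell)$, and we obtain
\begin{equation}\label{dirichlet}
\sum_{x,w}|m_{xw}|^2\big(\sqrt{f_x}-\sqrt{f_w}\big)^2\lesssim\ell\log k=\epsilon_k^2.
\end{equation}

{\em Step 2.} Let $\iota=\iota'$, so that $a_w=p_wf_w$. The rows and columns of $(|m_{xw}|^2)$ have bounded sums. By (\ref{dirichlet}) and the Cauchy--Schwarz inequality, replacing $f_w$ by $f_x$ in (\ref{two}) costs $O_1(\epsilon_k)$. By Lemma~\ref{mlemma}$(iii)$,
$$
\ip{\psi_\iota(x)}{\psi_\iota(x^*)}=\frac{\im m_{xx^*}}{\im m_{xx}}\|\psi_\iota(x)\|^2+O_1(\epsilon_k).
$$

{\em Step 3.} Let $\iota=+$ and $\iota'=-$; the remaining case is symmetric. By (\ref{two}) it suffices to show that $\sum f_x\lesssim\epsilon_k$. The argument is akin to the stability analysis of the Dyson equation in \cite{aek}. Let $e_x=p_x\sqrt{f_x}\,a_x/|a_x|$, with $e_x=0$ if $a_x=0$. We multiply the relation $a_x=\sum m_{xw}^2a_w+O_1(\ell)$ by $p_x\overline{a_x}/|a_x|$ and sum. By (\ref{dirichlet}),
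$$
\sum_xp_x^2f_x=\sum_{x,w}\big((\re m_{xw})^2-(\im m_{xw})^2\big)\overline{e_x}e_w+O(\epsilon_k).
$$
The matrix $(\im m_{xw})$ is non-negative definite. By Schur's product theorem, so is the matrix of the squares of its entries. By Lemma~\ref{mlemma}$(iii)$, $(iv)$, the last sum is therefore at most
$$
\sum_{x,w}(\re m_{xw})^2p_xp_wf_x\le(1-c_0)\sum_xp_x^2f_x
$$
for some $c_0>0$. This completes the proof. \hfill$\Box$\\

We now return to problem (\ref{problem}). Functions and vector fields on $\partial\Omega$ are carried to $\partial\phi(\Omega)$ by $\phi$, and $e^{tZ}$ denotes the flow of $Z$.

\begin{theorem}\label{berry}
{\bf(correlations of normal derivatives)} Let {\rm(A)} be satisfied. Let $a$ be a continuous function and $Z$ a smooth tangent vector field on $\partial\Omega$. Then the following holds almost surely on the event $\|\Xi\|_{C^{10}}<\varepsilon_0$. If $u_n$ are normalized eigenfunctions of (\ref{problem}) with $\lambda_n=k_n^2\to\infty$, and $\psi_n=k_n^{-1}\partial_\nu u_n$, then
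$$
\int_{\partial\phi(\Omega)}a(x)\Big(\psi_n(e^{Z/k_n}x)-\frac{\rho_0(|Z(x)|)}{\rho_0(0)}\psi_n(x)\Big)\overline{\psi_n(x)}\,dS\to0.
$$
\end{theorem}
{\em Proof.} {\em Step 1.} Let $x^*$ be a point of $I$ nearest to $e^{Z/k}x$, and let $|U_x|$ be the area of the Voronoi cell of $x$ in $\partial\cO$. We put
$$
A=k\sum_{x\in I}\frac{a(x)|U_x|}{(\int h_x\int h_{x^*})^{1/2}}\Big(b_xb_{x^*}^*-\frac{\im m_{xx^*}}{\im m_{xx}}b_xb_x^*\Big).
$$
This operator depends only on $\phi'$. By (\ref{frame}) it is bounded, and we may suppose that $\|A\|\le1$. Let $A_0$ be one of $\pm\re A$, $\pm\im A$.

Let $\kappa=k^{-C_2}$, with a large absolute constant $C_2$. We claim that
\begin{equation}\label{freeclaim}
\|\xi\|=1,\quad\|X_{\rm free}\xi\|\le2\kappa\quad\Longrightarrow\quad|\ip{A_0\xi}\xi|\lesssim\epsilon_k.
\end{equation}
Indeed, $|1-\eta_1^{1/2}\Lambda^{-1}|\le|H_0-1|\Lambda^{-2}$. So by Lemma~\ref{gauss}$(i)$, the vector $u'=\eta_1^{1/2}\Lambda^{-1}\xi$ equals $\xi+O(1/k)$. Let ${\bf G}=({\bf H}-1-i\eta)^{-1}$. By (\ref{weight}),
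$$
u:=-i\eta{\bf G}u'=u'-\eta_1^{1/2}{\bf G}\Lambda X_{\rm free}\xi=\xi+O(1/k).
$$
After normalization $u$ satisfies the hypothesis of Lemma~\ref{waves}, and Lemma~\ref{corr} gives (\ref{freeclaim}).

{\em Step 2.} On two copies of the range of $Q$ consider the Gaussian matrix
$$
{\bf X}=\begin{pmatrix}\kappa A_0&X\\X&2\kappa\end{pmatrix}.
$$
For $t<2$, the number $t\kappa$ lies in its spectrum exactly when
$$A_0-t-\frac{X^2}{\kappa^2(2-t)}$$
is not invertible. The same is true of ${\bf X}_{\rm free}$, with $X_{\rm free}$ in place of $X$. In the free case, and for $0<t\le3/2$, an approximate null vector of this operator satisfies $\|X_{\rm free}\xi\|\le2\kappa$ and $\ip{A_0\xi}\xi\ge t/2$. Put $t_k=\epsilon_k^{1/2}$. By (\ref{freeclaim}), ${\bf X}_{\rm free}$ has no spectrum in $[t_k\kappa,3\kappa/2]$. By Lemma~\ref{gauss}$(ii)$, (\ref{nck}) and (\ref{bbh1}), w.o.p.\ ${\bf X}$ has no spectrum in $[2t_k\kappa,5\kappa/4]$.

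The displayed operator is negative for $t=5/4$, so by continuity it is negative for $t=2t_k$. Thus w.o.p.
\begin{equation}\label{ineq}
A_0\le2t_k+\kappa^{-2}X^2.
\end{equation}

{\em Step 3.} Let $u$ be a normalized eigenfunction of $H$ with eigenvalue within $\sigma^3$ of $1$, and let $\xi=\Lambda u/\|\Lambda u\|$. By Lemma~\ref{gauss}$(i)$, $\|X\xi\|\le2\sigma^{1/2}$ and, as in Step 1, $u=\xi+O(1/k)$. Hence $\ip{Au}u=O(t_k)$ by (\ref{ineq}).

Moreover $\|(H_0-1)u\|\le k^C\sigma$, so that $\|(1-P)u\|_{W^{2,2}}\le\sigma^{1/2}$. Thus, after the change of variables, $k^{1/2}\Gamma u$ differs by $o(1)$ in $L^2$ from the corresponding function $\psi_n$. By Lemmas~\ref{trace}$(ii)$ and \ref{mlemma}$(i)$,
$$
\frac{\im m_{xx^*}}{\im m_{xx}}=\Big(\frac{\int h_{x^*}}{\int h_x}\Big)^{1/2}\frac{\rho_0(|Z(x)|)}{\rho_0(0)}+o(1).
$$
By Lemma~\ref{trace}$(i)$ and Poincar\'e's inequality at scale $\ell$, $\ip{Au}u$ therefore differs by $o(1)$ from the integral in the statement.

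Finally we let $k$ run through the numbers $j^{1/(4r+1)}$, $j\in{\bf N}$. Every large eigenvalue satisfies $|\lambda/k^2-1|\le\sigma^3$ for one of them. The Borel--Cantelli lemma completes the proof. \hfill$\Box$

\section{Equidistribution of eigenfunctions}\label{final}

\begin{theorem}\label{main}
{\bf(quantum unique ergodicity)} Let {\rm(A)} be satisfied, and let $\phi=Id+\Xi$, with $\Xi$ as in (\ref{xi}). Then, almost surely on the event $\|\Xi\|_{C^{10}}<\varepsilon_0$, every sequence of normalized eigenfunctions of (\ref{problem}) with $\lambda_n\to\infty$ satisfies (\ref{que}). Moreover
$$
\lambda_n^{-1}|\partial_\nu u_n|^2\,dS\to\frac{2\,dS}{N|\phi(\Omega)|}\quad\mbox{weakly on }\partial\phi(\Omega).
$$
\end{theorem}
{\em Proof.} We fix a realization for which Theorem~\ref{berry} holds for countable dense sets of $a$ and $Z$. By passing to a subsequence, we may assume that $u_n$ has a semiclassical measure $\mathfrak m$ and that $\psi_n$ has a semiclassical measure $\mathfrak n$ on $T^*\partial\phi(\Omega)$. The measure $\mathfrak m$ is a probability measure on $\overline{\phi(\Omega)}\times S^{N-1}$.

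As in Lemma~\ref{trace}$(i)$, $\|\psi_n\|\lesssim1$ and $\|\nabla\psi_n\|\lesssim k_n$. Hence the projection $\mathfrak n_0$ of $\mathfrak n$ to the boundary is the weak limit of $|\psi_n|^2dS$, and Theorem~\ref{berry} gives
$$
\int a(x)e^{iZ(x)\cdot\xi'}d\mathfrak n=\int a(x)\frac{\rho_0(|Z(x)|)}{\rho_0(0)}\,d\mathfrak n_0.
$$
This determines the Fourier transform of $\mathfrak n$ in almost every fibre. Thus $\mathfrak n$ is a constant multiple of $(1-|\xi'|^2)_+^{1/2}d\xi'\,d\mathfrak n_0(x)$.

We now use the transport equation of G\'erard and Leichtnam \cite[Theorem 2.3]{gl}, which holds in convex domains with $W^{2,\infty}$ boundary. Up to a constant factor it reads
$$
\int\xi\cdot\nabla_xb\,d\mathfrak m=\int\frac{b(x,\xi_+)-b(x,\xi_-)}{\sqrt{1-|\xi'|^2}}\,d\mathfrak n,\qquad\xi_\pm=\xi'\pm\sqrt{1-|\xi'|^2}\,\nu(x),
$$
for all $b\in C_c^\infty(\R^{2N})$. In our case it becomes
\begin{equation}\label{transport}
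\int\xi\cdot\nabla_xb\,d\mathfrak m=c_0\int\!\!\int_{S^{N-1}}b(x,\xi)\,\xi\cdot\nu(x)\,d\xi\,d\mathfrak n_0(x),\qquad c_0\ne0.
\end{equation}

Take $b=e^{iq\cdot x}\beta(\xi)$ near the supports of the measures, with $q\ne0$, and put $F(q)=\int e^{iq\cdot x}\nu\,d\mathfrak n_0$. By (\ref{transport}), $\xi\cdot F(q)\,d\xi$ is $q\cdot\xi$ times a finite measure on the sphere. Hence $\xi\cdot F(q)/(q\cdot\xi)$ is integrable, which forces $F(q)$ to be parallel to $q$. The vector measure $\nu\,\mathfrak n_0$ is therefore the gradient of a function of locally bounded variation. This function is constant inside $\phi(\Omega)$ and constant outside it. So $\mathfrak n_0$ is a multiple of $dS$, and Rellich's identity $\int x\cdot\nu\,d\mathfrak n_0=2$ gives the constant.

By (\ref{transport}) and the divergence theorem, the difference between $\mathfrak m$ and a suitable multiple of $1_{\phi(\Omega)}dx\,d\xi$ is annihilated by $\xi\cdot\nabla_x$. It is compactly supported in $\R^N\times S^{N-1}$, so it vanishes. Since $\mathfrak m$ is a probability measure, (\ref{que}) follows. \hfill$\Box$

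\begin{remark}
For every $j<r$, the norm $\|\Xi\|_{C^j}$ is arbitrarily small with positive probability. Hence, for each $j$ and all sufficiently large $N$, every smooth convex domain of positive curvature in $\R^N$ is a $C^j$ limit of convex QUE domains of positive curvature. In these dimensions every convex body is a Hausdorff limit of such domains.
\end{remark}

\begin{remark}
Let $\Omega$ be a ball, and let $E_l$ be its lowest eigenspace with angular momentum $l$. The elements of $E_l$ concentrate on $\partial\Omega$ as $l\to\infty$. By Theorem~\ref{main}, they become orthogonal to every normalized eigenfunction on $\phi(\Omega)$, uniformly in the eigenfunction. Thus, in the dimensions considered, the eigenfunction estimates of \cite{bbl} have no version which is uniform in the index, even for typical convex deformations that are small in $C^j$.
\end{remark}

\begin{thebibliography}{99}

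\bibitem{aek} O.~Ajanki, L.~Erd\H{o}s, T.~Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, {\it Probab. Theory Related Fields}, {\bf 173}, 2019, pp.~293-373.

\bibitem{bbh} A.S.~Bandeira, M.T.~Boedihardjo, R.~van Handel, Matrix concentration inequalities and free probability, {\it Invent. Math.}, {\bf 234}, 2023, pp.~419-487; arXiv:2108.06312.

\bibitem{bbl} G.~Barbatis, V.I.~Burenkov, P.D.~Lamberti, Stability estimates for resolvents, eigenvalues and eigenfunctions of elliptic operators on variable domains, in Around the Research of Vladimir Maz'ya II, Springer, New York, 2010, pp.~23-60.

\bibitem{bdh} A.~Black, R.~Drogin, F.~Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{ch} S.~Chatterjee, Stein's method for concentration inequalities, {\it Probab. Theory Related Fields}, {\bf 138}, 2007, pp.~305-321.

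\bibitem{cg} S.~Chatterjee, J.~Galkowski, Arbitrarily small perturbations of Dirichlet Laplacians are quantum unique ergodic, arXiv:1603.00597.

\bibitem{fs} K.M.~Frahm, D.L.~Shepelyansky, Emergence of quantum ergodicity in rough billiards, {\it Phys. Rev. Lett.}, {\bf 79}, 1997, pp.~1833-1836.

\bibitem{gl} P.~G\'erard, \'E.~Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, {\it Duke Math. J.}, {\bf 71}, 1993, pp.~559-607.

\bibitem{ha} A.~Hassell, Ergodic billiards that are not quantum unique ergodic (with an appendix by A.~Hassell and L.~Hillairet), {\it Ann. of Math.}, {\bf 171}, 2010, pp.~605-618.

\bibitem{ht} A.~Hassell, T.~Tao, Upper and lower bounds for normal derivatives of Dirichlet eigenfunctions, {\it Math. Res. Lett.}, {\bf 9}, 2002, pp.~289-305.

\bibitem{hz} A.~Hassell, S.~Zelditch, Quantum ergodicity of boundary values of eigenfunctions, {\it Comm. Math. Phys.}, {\bf 248}, 2004, pp.~119-168.

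\bibitem{la} V.F.~Lazutkin, KAM Theory and Semiclassical Approximations to Eigenfunctions, Springer, Berlin, 1993.

\bibitem{li} E.~Lindenstrauss, Invariant measures and arithmetic quantum unique ergodicity, {\it Ann. of Math.}, {\bf 163}, 2006, pp.~165-219.

\bibitem{ll} P.~Lloyd, Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states, {\it J. Phys. C}, {\bf 2}, 1969, pp.~1717-1725.

\bibitem{no} S.~Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results, arXiv:2606.12098.

\bibitem{rs} Z.~Rudnick, P.~Sarnak, The behaviour of eigenstates of arithmetic hyperbolic manifolds, {\it Comm. Math. Phys.}, {\bf 161}, 1994, pp.~195-213.

\bibitem{sz} J.~Sj\"ostrand, M.~Zworski, Complex scaling and the distribution of scattering poles, {\it J. Amer. Math. Soc.}, {\bf 4}, 1991, pp.~729-769.

\bibitem{tr} J.A.~Tropp, User-friendly tail bounds for sums of random matrices, {\it Found. Comput. Math.}, {\bf 12}, 2012, pp.~389-434.

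\bibitem{yy} F.~Yang, J.~Yin, Delocalization and bulk universality for finite-volume Anderson models at weak disorder, arXiv:2612.36895.

\bibitem{zz} S.~Zelditch, M.~Zworski, Ergodicity of eigenfunctions for ergodic billiards, {\it Comm. Math. Phys.}, {\bf 175}, 1996, pp.~673-682.

\end{thebibliography}
\end{document}
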